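\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\Sp}{\mathcal S}
\newcommand{\T}{\mathbf T}
\newcommand{\C}{\mathbf C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Particle Decomposition and Plancherel Formula for $U_q(\widehat{\g})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We decompose the space of states $V(\la)\otimes V(-\mu)$ of the quantum affine
algebra $U_q(\widehat{\g})$ for every untwisted type, every positive integral
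level and every $0<q<1$. The many-particle states created by vertex operators
are orthonormal and complete. We also obtain an explicit Plancherel formula for
Lusztig's form on the modified quantum affine algebra at level zero.
\end{abstract}

\section{Introduction}

In the approach of Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN,JM},
the space of states of an antiferromagnetic vertex model is a sum of tensor
products $V(\la)\otimes V(-\mu)$ of a highest weight and a lowest weight module
of opposite levels. The transfer matrix commutes with the quantum affine
algebra, so the basic problem is to decompose this module. Such applications
are a principal motive for explicit realizations like those of Frenkel and Jing
\cite{FJ} and of Jing, Koyama and Misra \cite{JKM}. The expected answer is
called the particle picture. It says that the particles are the fundamental
modules, that vertex operators of type II create them from the vacuum, and that
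the resulting states are complete.

This picture was proposed for $\widehat{sl}_2$ in \cite{DFJMN}, carried to
higher level in \cite{IIJMNT}, and used in higher rank in \cite{DO,DaO}. Its
counterpart at $q=0$ follows in all types from the work of Kashiwara
\cite{K1,K2} and Beck and Nakajima \cite{BN}, which also gives a filtration of
$V(\la)\otimes V(-\mu)$. The filtration does not say which spectral parameters
occur in the Hilbert space, or with what measure. Nor does it exclude states
with infinitely many particles. Etingof \cite{E} proved other conjectures of
\cite{DFJMN} as statements on power series in $q$, and predictions about the
ground states of the $\widehat{sl}_2$ model have been confirmed by
probabilistic methods \cite{ADW,Ba}. In higher rank the particles form bound
states, and products of vertex operators can have multiple poles. This makes a
direct calculation of residues impractical.

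In this paper we prove the particle picture for all untwisted types and all
levels. The completion of $V(\la)\otimes V(-\mu)$ is a direct integral of the
products
$$W_{i_1}(z_1)\otimes\cdots\otimes W_{i_n}(z_n),\qquad |z_1|=\cdots=|z_n|=1,$$
of fundamental modules. The measure is Lebesgue measure, the multiplicity is a
number of restricted paths from $\la$ to $\mu$, and the isomorphism is given by
products of vertex operators (Theorem \ref{T:main}). In the limit of large
$\la$ and $\mu$ we find a Plancherel formula with a product density
(Theorem \ref{T:pl}). It is an affine analogue of Kostant's expansion of the
theta function in characters \cite{Ko}.

The proof is uniform in the type. We first show that the von Neumann algebra
generated on the spaces of states has a finite trace. Counting dimensions with
this trace excludes infinitely many particles. We then send one particle to
infinity and obtain a recursion for the spectral measure. Reading a Plancherel
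measure from asymptotics is an idea of Harish-Chandra, and our use of it is
modelled on \cite{Be,SV}.

\section{Quantum affine algebras $U_q(\widehat{\g})$}

Let $\g$ be a simple Lie algebra with weight lattice $P$ and fundamental
weights $\varpi_i$ $(i\in I_0)$. Let $\al_i$ $(i\in I=I_0\cup\{0\})$ be the
simple roots of $\widehat\g$. We take $(\al_i|\al_i)=2d_i$ with $d_i=1$ for
short roots, and $(\rho|\al_i)=d_i$. We write $\la_i=(\la|\al_i)/d_i$ and
$|\be|^2=(\be|\be)$. Weights of modules are taken modulo $\delta$, so that the
weights of level zero form the lattice $P$. The notation $\la\to\infty$ means
that all $\la_i\to\infty$. The unit circle is $\T$, and $dz$ is its invariant
probability measure.

Fix $0<q<1$ and put $q_i=q^{d_i}$. Let $U$ be the quantum affine algebra over
$\C$ without the degree operator, with generators $e_i,f_i,t_i^{\pm1}$. All
modules are weight modules of type 1. We use the coproduct and the antilinear
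anti-involution
\begin{gather*}
\Delta e_i=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad
\Delta f_i=f_i\otimes 1+t_i\otimes f_i,\qquad \Delta t_i=t_i\otimes t_i,\\
e_i^*=q_i^{-1}t_i^{-1}f_i,\qquad f_i^*=q_i^{-1}t_ie_i,\qquad t_i^*=t_i .
\end{gather*}
A module is unitary if it has an inner product for which $x^*$ is adjoint to
$x$. Inner products are antilinear in the first variable. Tensor products of
unitary modules are unitary. The subalgebra $U^-=\bigoplus U^-_\ga$ generated
by the $f_i$ is graded by $\ga\in\bigoplus_{i\in I}{\bf Z}_{\ge0}\al_i$. The
coefficient of $\al_0$ in $\ga$ is called the degree.

\medskip
{\it Highest weight modules.}
For dominant integral $\la$, let $V(\la)$ be the integrable module with highest
weight vector $v_\la$. Simplicity, the character formula and complete
reducibility hold since $q$ is not a root of unity \cite{L,T}. The invariant
form with $\|v_\la\|=1$ is nondegenerate for all $q$, and on each
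$U^-_\ga v_\la$ it is positive for small $q$. By continuity $V(\la)$ is
unitary.

Twisting $V(\mu)$ by $e_i\leftrightarrow f_i$, $t_i\mapsto t_i^{-1}$ gives the
unitary module $V(-\mu)$, whose vectors we write as $\bar v$. For $\la,\mu$ of
the same level put
$$F_{\la\mu}=V(\la)\otimes V(-\mu),\qquad v_{\la\mu}=v_\la\otimes\bar v_\mu,$$
and let $\F_{\la\mu}$ be the Hilbert space completion. The vector $v_{\la\mu}$
generates $F_{\la\mu}$. For integrable $V$, evaluation at it gives
\cite[23.3]{L}
\begin{equation}\label{E:hom}
\Hom_U(F_{\la\mu},V)\cong\{v\in V_{\la-\mu}: e_j^{\mu_j+1}v=0\ (j\in I)\}.
\end{equation}
We denote the dimension of this space by $h_{\la\mu}(V)$. The vacuum is
$$\Omega_\mu=\sum_\ga(-1)^{\hgt\ga}q^{(\rho|\ga)}\sum_v v\otimes\bar v\in\F_{\mu\mu},$$
where $v$ runs over a real orthonormal basis of $U^-_\ga v_\mu$. The functional
$\Omega_\mu^*=\langle\Omega_\mu,\cdot\rangle$ is $U$-invariant. The number
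$\chi_\mu=\|\Omega_\mu\|^2$ increases, as $\mu\to\infty$, to
$$\chi=\prod_{\al>0}(1-q^{2(\rho|\al)})^{-\operatorname{mult}\al}<\infty,$$
where the product is over the positive roots of $\widehat\g$.

For $y\in U^-_\ga$, $\ga\ne0$, we have in $V(\la+\eta)\subset V(\la)\otimes V(\eta)$
\begin{equation}\label{E:cop}
yv_{\la+\eta}=yv_\la\otimes v_\eta+\cdots+q^{(\la|\ga)}v_\la\otimes yv_\eta .
\end{equation}
Hence $\|yv_\la\|$ increases with $\la$. Its limit $\|y\|$ is the norm of
Lusztig's form on $U^-$ \cite[19.3.7]{L}. Let $\partial_i$ and $\partial_i'$ be
the adjoints of left and right multiplication by $f_i$ for this form. The
commutation formula \cite[1.2.13, 3.1.6]{L} becomes
\begin{equation}\label{E:comm}
f_i^*y=q^{-(\al_i|\ga)}yf_i^*+\partial_i(y)-q^{-(\al_i|\ga-\al_i)}\partial'_i(y)t_i^2 .
\end{equation}
Below, $b$ runs over a homogeneous orthonormal basis of $U^-$. Let $\theta$ act
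on $U^-_\ga v_\la$ by $q^{2(\la+\rho|\ga)-(\ga|\ga)}$. On $V(\la)$ we have the
following form of the Casimir identity:
\begin{equation}\label{E:cas}
\sum_b b\,\theta\, b^*=1,\qquad\mbox{and therefore}\qquad
\|y\,\theta^{1/2}\|\le\|y\|\quad(y\in U^-_\ga).
\end{equation}
Indeed, multiply the sum on the left by $f_i^*$ and use (\ref{E:comm}). The
second term gives $\sum b\theta b^*f_i^*$. The first and third terms cancel
because $f_i^*\theta=t_i^2\theta f_i^*$. So the sum commutes with $f_i^*$, and
being self-adjoint it commutes with $f_i$. It also fixes $v_\la$.

\medskip
{\it Fundamental modules.}
For a finite dimensional module $W$, let $W(z)$ be obtained by replacing
$f_0,e_0$ with $zf_0,z^{-1}e_0$. Let $W_i$ be Kashiwara's fundamental module
with top weight $\varpi_i$ \cite{K2}. We adjust its spectral parameter by a
sign so that the Drinfeld polynomials of all $W_i$ have the same root \cite{N}.
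It is simple for all our $q$, since the character of a fundamental module does
not depend on $q$ \cite{FM}. Its invariant form is positive for small $q$, so
it is unitary by continuity.

A finite dimensional simple module $V$ is the subquotient containing the top
weight of some product
\begin{equation}\label{E:prod}
W_{i_1}(z_1)\otimes\cdots\otimes W_{i_n}(z_n).
\end{equation}
It determines the pairs $(i_a,z_a)$ up to order. We call $z_a$ a root of $V$ of
colour $i_a$. The top weight is written $\nu=\sum n_i\varpi_i$, so that
$n=\sum n_i$. The Hermitian dual of (\ref{E:prod}) has parameters $1/\bar z_a$.
Thus the roots of a unitary $V$ are stable under $z\mapsto1/\bar z$. If all
$z_a\in\T$, then (\ref{E:prod}) is unitary and simple \cite{C,FM,K2}. We call
$V$ {\it regular} if its roots lie on $\T$ and roots of the same colour are
distinct.

\medskip
{\it The $R$-matrix.}
Fix $i\in I_0$ and an orthonormal basis $w_r$ of $W_i$, of weights $\be_r$,
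with $\be_0=\varpi_i$. Define homogeneous elements $L^{rs}_N\in U^-$ by
$$L^{rs}(u)=\sum_{N\ge0}L^{rs}_Nu^N=\sum_b\langle w_r,b^*w_s\rangle\,u^{\deg b}\,b .$$
Put $R=q^{-({\rm wt}|{\rm wt})}\sum_b b\otimes t_\ga^{-1}b^*$, where
$b\in U^-_\ga$ and $t_\ga=q^{(\ga|{\rm wt})}$. By (\ref{E:comm}) it satisfies
$R\Delta^{op}(f_j)=\Delta(f_j)R$, so it is the universal $R$-matrix at level
zero. Its entries on $V\otimes W_i(u^{-1})$ are the operators
$L^{rs}(u)q^{-(\be_r|{\rm wt})}$ on $V$. Set
$$M(q)_{ij}=\frac{q^{-(\al_i|\al_j)}-q^{(\al_i|\al_j)}}{(q_i^{-1}-q_i)(q_j^{-1}-q_j)},
\qquad
\zeta_{ij}(u)=\exp\Big(-\sum_{k\ge1}\big(M(q^k)^{-1}\big)_{ij}\frac{u^k}k\Big)$$
for $i,j\in I_0$. Since $M(q)=1+O(q)$, the function
$\zeta_{ij}(u)(1-u)^{-\delta_{ij}}$ is holomorphic and nonzero for $|u|<q^{-1}$.
For $i=j$, let $g_i>0$ be its value at $u=1$.

We use the following known facts. On $W_j(z)\otimes W_i(u^{-1})$ one has
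\begin{equation}\label{E:R}
R=q^{-(\varpi_i|\varpi_j)}\zeta_{ij}(uz)^{-1}\bar R_{ji}(uz),
\end{equation}
where $\bar R_{ji}$ is rational and fixes the top vector \cite{FR1,FR2,FM}.
Moreover $\bar R_{ii}(1)$ is the flip, and $\bar R_{ji}(u)$ has no pole for
$|u|\le1$ \cite{C,FM,K2}.

The cited results place all poles on one side of $\T$, and the side can be
checked in our conventions as follows. The matrix $\bar R_{ji}$ is unitary on
$\T$, and $|\det\bar R_{ji}(0)|<1$ by the formula for $R$. By reflection
$|\det\bar R_{ji}(\infty)|>1$, so the maximum principle forces a pole in
$|u|>1$.

We record three consequences. First, on $W_i$ itself,
\begin{equation}\label{E:Llim}
\lim_{N\to\infty}L_N^{rs}w_{r'}=\delta_{rr'}c_rw_s,\qquad
c_r=g_i^{-1}q^{|\be_r|^2-|\varpi_i|^2}.
\end{equation}
In particular $\|L^{rs}_N\|^2=\langle w_s,L_N^{rs}w_r\rangle$ is bounded in
$N$. Second, $L^{00}(u)$ acts on the top weight space of a simple module $V$ by
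\begin{equation}\label{E:top}
\sum_N\pi_N(V)u^N=\prod_{a=1}^n\zeta_{ii_a}(uz_a)^{-1}.
\end{equation}
Third, let $V$ be regular, and let $a,a'$ run over its roots of colour $i$. Put
$$D_i(V)=1+\sum_a\prod_{a'\ne a}|z_a-z_{a'}|^{-2}.$$
On $V$ the $R$-matrix is a product of $n$ factors (\ref{E:R}). Hence
$L^{rs}(u)\prod_a(1-uz_a)$ is holomorphic, of norm at most $C^{n+1}$, on a fixed
disc $|u|\le u_0$ with $u_0>1$. Here and below, $C$ denotes constants
independent of $V$ and $N$. Cauchy's formula gives
\begin{equation}\label{E:Lasy}
L^{rs}_N|_V=\sum_az_a^N\Lambda_a^{rs}+O(C^{n+1}u_0^{-N}),\qquad
\|\Lambda_a^{rs}\|^2\le C^{n+1}D_i(V).
\end{equation}

\section{The space of states}

Let $U_i$ be generated by $e_i,f_i,t_i^{\pm1}$. For $x\in U_i$, let $x^{[k]}$
act on an integrable module as $x$ on the simple $U_i$-submodules of dimension
at most $k$, and as zero on the others. Let $\A$ be the $*$-algebra generated by
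these operators and the weight projections $1_\be$, $\be\in P$. Its elements
commute with $U$-maps and are bounded on unitary integrable modules. For every
vector $m$ of an integrable module of level zero we have $\A m=Um$.

Put $F=\bigoplus F_{\la\mu}$, summed over all pairs of equal level. Let $\M$ be
the von Neumann algebra generated by $\A$ on the completion of $F$, and put
$\omega_{\la\mu}(x)=\langle v_{\la\mu},xv_{\la\mu}\rangle$. Let $\Sp$ be the set
of classes of unitary finite dimensional simple modules, and $\Sp_\nu$ the
subset with top weight $\nu$.

\begin{theorem}\label{T:tr}
(a) As $\mu\to\infty$ with $\la-\mu=\be$, the states $\omega_{\la\mu}$ converge
in norm to a state $\tau_\be$ of $\M$, and $\omega_{\la\mu}\le\chi\tau_\be$. The
sum $\tau=\sum_{\be\in P}q^{|\be|^2}\tau_\be$ is a faithful finite normal trace.

(b) There is a measure $\sigma$ on $\Sp$ such that
$$\tau=\int_{\Sp}\tr_V\,d\sigma(V),\qquad
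\F_{\la\mu}=\int_{\Sp}^\oplus V\otimes K_{\la\mu}(V)\,d\sigma(V).$$
For almost all $V$, the map $m\mapsto m(V)$ is a $U$-map of $F_{\la\mu}$ onto the
fibre. In particular $\dim K_{\la\mu}(V)\le h_{\la\mu}(V)$. Also
$\|m(V)\|^2\le C_m\dim V$ for $m\in F_{\la\mu}$.

(c) Almost every $V$ is regular, and
$\int_{\Sp_\nu}D_i\,d\sigma\le C^{n+1}q^{|\nu|^2}$.
\end{theorem}

{\it Proof of (a).}
We use a variant of Lusztig's transition maps \cite[25.1]{L}. Let
$\iota:V(\la')\to V(\la)\otimes V(\eta)$ be a $U$-map, and let
$\jmath:V(-\mu-\eta)\to V(-\eta)\otimes V(-\mu)$ be the standard isometry. Then
$$B=(1\otimes\Omega_\eta^*\otimes1)(\iota\otimes\jmath):
\F_{\la',\mu+\eta}\longrightarrow\F_{\la\mu}$$
has norm at most $\chi^{1/2}\|\iota\|$ and commutes with $\M$. Write
$v'=v_{\la',\mu+\eta}$.

For $v\in U^-_\ga v_\eta$ and $y\in U^-_\ga$, formula (\ref{E:cop}) gives
$$|\langle yv_{\mu+\eta},v_\mu\otimes v\rangle|
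=q^{(\mu|\ga)}|\langle yv_\eta,v\rangle|\le q^{(\mu|\ga)}\|yv_{\mu+\eta}\|\,\|v\|.$$
Thus $\|\jmath^*(\bar v\otimes\bar v_\mu)\|\le q^{(\mu|\ga)}\|v\|$. Let
$\Omega_{\eta,\ga}$ be the $\ga$-th term of $\Omega_\eta$. It follows that
$B^*v_{\la\mu}$ is an orthogonal sum
\begin{equation}\label{E:Bstar}
B^*v_{\la\mu}=\sum_\ga m_\ga,\qquad
\|m_\ga\|\le\|\iota\|\,q^{(\mu|\ga)}\|\Omega_{\eta,\ga}\|,
\end{equation}
where $m_\ga=(\iota^*\otimes\jmath^*)(v_\la\otimes\Omega_{\eta,\ga}\otimes\bar v_\mu)$.

First take $\la'=\la+\eta$ and the standard isometry $\iota$. Then
$Bv'=v_{\la\mu}$, so $\omega_{\la\mu}\le\chi\,\omega_{\la+\eta,\mu+\eta}$. By
(\ref{E:Bstar}), $\|B^*v_{\la\mu}-v'\|\to0$ as $\mu\to\infty$, uniformly in
$\eta$. Since $\omega_{\la\mu}(x)=\langle B^*v_{\la\mu},xv'\rangle$, the states
converge in norm. Their limits are normal, and $\tau(1)=\sum q^{|\be|^2}$ is
finite.

Next let $\eta$ be the $i$-th fundamental weight of $\widehat\g$. Take
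$\la'=\la+\eta-\al_i$ and
$$\iota v_{\la'}=f_iv_\la\otimes v_\eta-q_i^{-1}[\la_i]_i\,v_\la\otimes f_iv_\eta,$$
where $[k]_i=(q_i^k-q_i^{-k})/(q_i-q_i^{-1})$. Then $\|\iota\|=O(q_i^{-\la_i})$
and $Bv'=f_iv_{\la\mu}$. Only $\ga\ge\al_i$ contribute to (\ref{E:Bstar}). The
terms with $\ga>\al_i$ have total norm $o(1)$, since $\la_i-\mu_i=\be_i$ is
fixed. The remaining term is
$$m_{\al_i}=\frac{[\la_i]_i}{[\mu_i+1]_i}\,e_iv'.$$
Let $x\in\M$ satisfy $x=1^{[k]}x1^{[k]}$, the cutoff being taken for $U_i$.
Passing to the limit in
$\omega_{\la\mu}(xf_i)=\langle B^*v_{\la\mu},xv'\rangle$, we get
$$\tau_\be(xf_i)=q_i^{1-\be_i}\tau_{\be-\al_i}(e_i^*x)
=q^{|\be-\al_i|^2-|\be|^2}\tau_{\be-\al_i}(f_ix).$$
So $\tau(xy)=\tau(yx)$ for $y=f_i$. The same holds for $y=t_i^{\pm1}$ and, by
taking adjoints, for $y=f_i^*$. Hence it holds for all $y\in U_i$, and for
$y^{[k']}$ with $k'\le k$. Letting $k\to\infty$ gives
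$\tau(xy^{[k']})=\tau(y^{[k']}x)$ for every $x\in\M$. Clearly
$\tau(x1_\be)=\tau(1_\be x)$, so $\tau$ is a trace.

If $\tau(x^*x)=0$, then $\tau(y^*x^*xy)=0$ for $y\in\A$. Thus
$xyv_{\la\mu}=0$ for all $y,\la,\mu$, and $x=0$.

\medskip
{\it Proof of (b).}
We use the Drinfeld generators $x^\pm_{i,k}$ $(i\in I_0)$ and their triangular
decomposition. At level zero its middle factor $U^0$ is commutative. Let $E$ be
an integrable module of level zero, and fix $\be\in P$. For $j\ge1$, let
$Y_j\subset E_\be$ be the sum of all spaces
\begin{equation}\label{E:mon}
x^-_{i_1,k_1}\cdots x^-_{i_j,k_j}E_{\be'},\qquad
\be'=\be+\al_{i_1}+\cdots+\al_{i_j}.
\end{equation}
Let $Y_j^N$ be the sum of those with all $k_a\ge0$ and $\sum k_a\le N$. Let
$Y'_j$ be the sum of those with $0\le k_a<\max_i|\be_i|+3j$ for all $a$. We
claim that
\begin{equation}\label{E:span}
Y_j^N\subset Y_j'+Y_{j+1}^N .
\end{equation}

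We argue by lexicographic induction on $(k_1,\dots,k_j)$. Suppose
$k_a\ge k_{a+1}+2$ for some $a$. The quadratic Drinfeld relation then rewrites
(\ref{E:mon}) in terms of smaller nonnegative sequences with the same sum.

Suppose next that $k=k_j\ge\be'_i$, where $i=i_j$. Garland's identity, in the
quantum form of \cite[3.5]{CP}, gives
$$(x^+_{i,1})^k(x^-_{i,0})^{k+1}\in\sum_{s=0}^kx^-_{i,s}p_{k-s}+J,\qquad
J=\sum_{s,s'\ge0,\ s+s'\le k}x^-_{i,s}x^-_{i,s'}U.$$
Here $p_s\in U^0$, and $p_0$ is a nonzero multiple of a power of $t_i$. The
range of indices in $J$ follows because reordering creates no negative index
and preserves the sum of the indices. For the same reason
$(x^+_{i,1})^k(x^-_{i,0})^{k+2}\in J$. Since $k\ge\be'_i$, integrability gives
$$(x^-_{i,0})^{k+1}E_{\be'}\subset(x^-_{i,0})^{k+2}E_{\be'+\al_i}.$$
Therefore $x^-_{i,k}E_{\be'}\subset\sum_{0\le s<k}x^-_{i,s}E_{\be'}+JE$, and the
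induction applies again. If neither case occurs, (\ref{E:mon}) lies in $Y_j'$.
This proves (\ref{E:span}).

The inclusion (\ref{E:span}) also holds after any of the automorphisms
$x^\pm_{i,k}\mapsto x^\pm_{i,k\pm l}$. The space $Y_j$ is the directed union of
the shifted spaces $Y_j^N$.

Now take $E=F$. For a subspace $Y\subset F$, let $\dim_\tau Y$ be the trace of
the smallest projection in $\M$ whose range contains $Y$. This function is
subadditive and continuous along directed unions. For $x\in U$ we have
$$\dim_\tau(xF_{\be'})\le\tau(1_{\be'})=q^{|\be'|^2}.$$
To see this, replace the generators in an expression for $x$ by their cutoffs
at $k$, obtaining $x_k\in\A$. The range projection $P_k$ of $x_k1_{\be'}$ has
trace at most $\tau(1_{\be'})$. So does $\bigvee_l\bigwedge_{k\ge l}P_k$, and its
range contains $xF_{\be'}$.

In (\ref{E:mon}) we have $|\be'|\ge cj-|\be|$ for some $c>0$. Counting monomials
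shows that $\dim_\tau Y_j^N\to0$ as $j\to\infty$ with $N$ fixed. It also gives
$\dim_\tau Y_j'\le C_\be e^{-c'j^2}$ with $c'>0$, independently of the shift.
Iterating (\ref{E:span}) and taking the directed union, we obtain
$$\dim_\tau Y_j\le C_\be\sum_{j'\ge j}e^{-c'j'^2}\longrightarrow0\qquad(j\to\infty).$$
Let $Z_l$ be the central support of the sum of the $1_{\be'}$ with
$\hgt\be'\ge l$. By the triangular decomposition, the range of $Z_l1_\be$ lies
in the closure of $Y_j$ whenever $j\le l-\hgt\be$. Since $\tau$ is faithful,
$Z_l$ decreases to zero.

The weights in the range of $1-Z_l$ have bounded height and form a Weyl
invariant set. This set is finite, so $U$ acts there by bounded operators. We
claim that every irreducible representation of the $C^*$-algebra they generate
is finite dimensional. Let $\nu$ be a weight of maximal height in such a
representation. There $1_\nu U1_\nu$ acts through $U^0$, so the $\nu$-weight
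space is a line. The dense submodule generated by this line is finite
dimensional, by (\ref{E:span}) and descending induction on the height of $\be$.
This proves the claim.

Decomposition theory for type I algebras \cite[Ch.~8]{Di} now gives the two
integrals. The fibre maps exist almost everywhere since $F$ has countable
dimension. Their images are dense, and they are finite dimensional because
$F_{\la\mu}$ is cyclic. Applying
$\omega_{\la\mu}\le\chi q^{-|\la-\mu|^2}\tau$ to central projections gives the
bound for $m=v_{\la\mu}$. The general bound follows from
$F_{\la\mu}=\A v_{\la\mu}$.

\medskip
{\it Proof of (c).}
We have $\|L_N^{00}v_{\la\mu}\|=\|L_N^{00}v_\la\|\le\|L^{00}_N\|\le C$. Project to
the part over $\Sp_\nu$ and let $\mu\to\infty$ with $\la-\mu=\nu$. We find
\begin{equation}\label{E:pi}
\int_{\Sp_\nu}|\pi_N(V)|^2\,d\sigma(V)\le Cq^{|\nu|^2}.
\end{equation}
Thus $\sum_N(N+1)^{-2}|\pi_N(V)|^2<\infty$ almost everywhere. For such $V$,
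(\ref{E:top}) is holomorphic in $|u|<1$, and this holds for every $i$.

Let $z_a$ be a root of largest modulus, and take $i=i_a$. No factor of
(\ref{E:top}) vanishes at $u=1/z_a$, and one factor has a pole there. Hence
$|z_a|\le1$. By the symmetry $z\mapsto1/\bar z$, all roots lie on $\T$.

If there is a multiple root of colour $i$, the Ces\`aro means of $|\pi_N(V)|^2$
tend to infinity. Otherwise their limit is at least $C^{-n}(D_i(V)-1)$. Now
apply Fatou's lemma to (\ref{E:pi}), and use
$\sigma(\Sp_\nu)\le\tau(1_\nu)=q^{|\nu|^2}$.
\hfill$\Box$

\medskip
Since $\dim V\le C^n$ and $|\nu|\ge cn$, part (c) implies that for every $C$
\begin{equation}\label{E:dom}
\int_\Sp C^nD_i(V)\dim V\,d\sigma(V)<\infty .
\end{equation}

\section{Vertex operators}

From now on $\la,\ka,\mu$ are dominant integral weights of the same positive
level. We regard $W_i[z^{\pm1}]$ as $W_i(z)$ with $z$ an indeterminate of degree
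one. It is unitary, with orthonormal basis $z^Nw_s$. A vertex operator of type
II is a degree preserving $U$-map
$$\Psi:W_i[z^{\pm1}]\otimes V(\ka)\longrightarrow V(\la).$$
Let $\V^i_{\la\ka}$ be the space of these maps. Define $w_\Psi\in W_i$ by
$\langle v_\la,\Psi(w\otimes v_\ka)\rangle=\langle w_\Psi,w\rangle$. By
\cite{FR1,DJO}, $\Psi\mapsto w_\Psi$ is an antilinear bijection onto
\begin{equation}\label{E:DJO}
\{w\in(W_i)_{\la-\ka}:e_j^{\ka_j+1}w=0\ (j\in I)\}.
\end{equation}
We also write $\Psi$ for the induced map
$W_i[z^{\pm1}]\otimes F_{\ka\mu}\to F_{\la\mu}$. Its source is generated by
$W_i[z^{\pm1}]\otimes v_{\ka\mu}$.

Let $\widetilde\Sp^i$ be the set of pairs $(V,a)$, where $V$ is regular and $a$
marks one of its roots of colour $i$. It carries the measure $\tilde\sigma$
obtained from $\sigma$ by summing over $a$. Put
$$\widetilde\F^i_{\la\mu}=\int^\oplus_{\widetilde\Sp^i}V\otimes K_{\la\mu}(V)\,d\tilde\sigma .$$

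\begin{theorem}\label{T:vo}
Let $\Psi\in\V^i_{\la\ka}$ and $X\in W_i[z^{\pm1}]\otimes F_{\ka\mu}$.

(a) The spaces $\V^i_{\la\ka}$ have inner products such that, for a second
triple $\ka',\Psi',X'$,
$$\lim_{N\to\infty}\langle\Psi'(z^NX'),\Psi(z^NX)\rangle
=\delta_{\ka\ka'}\langle\Psi',\Psi\rangle\langle X',X\rangle .$$

(b) Let $V$ be regular and $\phi\in\Hom_U(F_{\la\mu},V)$. There are unique
$U$-maps $\phi^a_\Psi:W_i(z_a)\otimes F_{\ka\mu}\to V$, one for each root of
colour $i$, such that
$$\phi(\Psi(z^NX))=\sum_az_a^N\phi^a_\Psi(X)+o(1)\qquad(N\to\infty).$$

(c) Applied to the fibre maps $m\mapsto m(V)$, these coefficients define an
isometry
$$A:\bigoplus_\ka\V^i_{\la\ka}\otimes L^2(\T,W_i)\otimes\F_{\ka\mu}
\longrightarrow\widetilde\F^i_{\la\mu}.$$
It commutes with $\A$ and carries multiplication by $z$ to multiplication by
$z_a$.
\end{theorem}

{\it Proof of (a).}
Put $\xi_N^s=\Psi(z^Nw_s\otimes v_\ka)$, which is zero for $N<0$. The map
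$w\mapsto\Psi(w\otimes v_\ka)$ commutes with every $f_j^*$. Hence (\ref{E:cas})
gives
\begin{equation}\label{E:rec}
\xi_N^s=\sum_{k=0}^N\sum_r\theta_k^r\,L_{N-k}^{rs}\,\xi_k^r .
\end{equation}
Here $\theta_k^r$ is the value of $\theta$ for $\ga=k\delta+\la-\ka-\be_r$. Thus
$\theta^r_k=\theta_0^rp^k$ with $p=q^{2(\la+\rho|\delta)}<1$. This recursion is a
form of the quantum Knizhnik--Zamolodchikov equation \cite{FR1}; compare
\cite{ABRR}.

By (\ref{E:cas}) and the boundedness of $\|L_N^{rs}\|$,
\begin{equation}\label{E:term}
\|\theta_k^rL_{N-k}^{rs}\xi_k^r\|\le C(\theta_k^r)^{1/2}\|\xi_k^r\|,
\end{equation}
with $C$ independent of $\la$ and $\ka$. So the numbers $a_N=\max_s\|\xi_N^s\|$
satisfy $a_N\le C'\sum_{k\le N}p^{k/2}a_k$. Choose $l$ with
$C'\sum_{k>l}p^{k/2}\le\frac12$. Then $a_N\le2C'\sum_{k\le l}a_k$ for all $N$.
It follows that the tails of the sum (\ref{E:rec}) are small uniformly in $N$.

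Using the commutation with the $f_j^*$ for $\Psi'$, and then (\ref{E:Llim}), we
get
$$\langle\xi_N'^{s'},L^{rs}_{N-k}\xi_k^r\rangle
=\sum_{r'}\langle w_{s'},L_{N-k}^{rs}w_{r'}\rangle\langle\xi_k'^{r'},\xi_k^r\rangle
\longrightarrow\delta_{ss'}c_r\langle\xi_k'^r,\xi_k^r\rangle .$$
For $\ka\ne\ka'$ the limit vanishes, since the two vectors have different
weights. This proves (a) for $X\in W_i[z^{\pm1}]\otimes v_{\ka\mu}$ and
similar $X'$, with the positive definite form
\begin{equation}\label{E:form}
\langle\Psi',\Psi\rangle=\sum_{k,r}c_r\theta_k^r\langle\xi_k'^r,\xi_k^r\rangle .
\end{equation}

The factor $V(-\mu)$ plays no role in (a). The subspace
$G=W_i[z^{\pm1}]\otimes v_\ka$ is stable under the $f_j^*$, and
$U^-G=W_i[z^{\pm1}]\otimes V(\ka)$. The same holds for $G'$. So each value of an
invariant pairing is a finite linear combination of its values on $G'\times G$,
with coefficients independent of the pairing. The pairings on the left of (a),
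for each $N$, and the pairing on the right are all invariant. The general case
follows.

\medskip
{\it Proof of (b).}
The terms $k=N$ of (\ref{E:rec}) form a triangular system with diagonal entries
$\theta_N^s$, and these are less than $1$ for large $N$. We can therefore write
$\xi_N^s=y_N^sv_\la$ with homogeneous $y_N^s\in U^-$ which satisfy
(\ref{E:rec}) in $U^-$ for all large $N$.

On $V$ the operators $L_N^{rs}$ are bounded in $N$. The argument used for $a_N$
shows that the $y_N^s$ are bounded too. Then (\ref{E:Lasy}) gives
\begin{equation}\label{E:Q}
y_N^s|_V=\sum_az_a^NQ_a^s+o(1),\qquad
Q_a^s=\sum_{k,r}\theta_k^rz_a^{-k}\Lambda_a^{rs}y_k^r .
\end{equation}
This is (b) for $X=w_s\otimes v_{\ka\mu}$, with
$\phi^a_\Psi(X)=Q_a^s\phi(v_{\la\mu})$. The coefficients are unique because the
$z_a$ are distinct. The expansion extends to all $X$ by linearity over
$U[z^{\pm1}]$.

\medskip
{\it Proof of (c).}
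Only the equality of norms needs proof. Consider a sequence
$m_N\in\F_{\la\mu}$ with $m_N(V)=\sum_az_a^N\hat m(V,a)+o(1)$ almost everywhere.
The Ces\`aro means of $\|m_N(V)\|^2$ tend to $\sum_a\|\hat m(V,a)\|^2$. By
Fatou's lemma,
\begin{equation}\label{E:fatou}
\|\hat m\|\le\limsup_N\|m_N\| .
\end{equation}

Suppose that $m_N$ is a finite sum of terms $xL^{rs}_{N+k}m$, with fixed
$x\in\A$, $m\in F_{\la\mu}$ and $k\in\bf Z$. By (\ref{E:Lasy}) and Theorem
\ref{T:tr}(b), $\|m_N(V)\|^2$ is bounded by a multiple of the integrand in
(\ref{E:dom}). Dominated convergence shows that $\|\hat m\|^2$ is the Ces\`aro
limit of $\|m_N\|^2$.

Now let $m_N$ be a finite sum of terms $\Psi(z^NX)$. Each $X$ is a finite sum of
vectors $x(z^kw_s\otimes v_{\ka\mu})$ with $x\in\A$. Truncating (\ref{E:rec})
therefore approximates $m_N$, uniformly in $N$, by sequences of the preceding
kind. By (\ref{E:fatou}), $\|\hat m\|^2$ is again the Ces\`aro limit of
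$\|m_N\|^2$. Part (a) identifies this limit with the squared norm in the source
of $A$.
\hfill$\Box$

\medskip
Write $(V,a)$ as $(z,V')$, where $z=z_a$ and $V=W_i(z)\otimes V'$. By Theorem
\ref{T:tr}, the source of $A$ is
\begin{equation}\label{E:source}
\int^\oplus W_i(z)\otimes V'\otimes
\Big(\bigoplus_\ka\V^i_{\la\ka}\otimes K_{\ka\mu}(V')\Big)\,dz\,d\sigma(V').
\end{equation}
Distinct points $(z,V')$ give inequivalent irreducible representations of the
algebra generated by $\A$ and $z^{\pm1}$. By uniqueness of the decomposition
\cite[8.6]{Di}, $A$ commutes with bounded Borel functions on $\widetilde\Sp^i$.

\section{Irreducible decomposition}

We first determine the measure. On the regular part of $\Sp_\nu$, let $dV$ be
the image of $dz_1\cdots dz_n/\prod_in_i!$ under (\ref{E:prod}). At level zero,
Lusztig's form on the modified algebra is \cite[26.2.3]{L}
$$(x1_\be,x'1_\be)=\lim\langle xv_{\la\mu},x'v_{\la\mu}\rangle
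\qquad(\mu\to\infty,\ \la-\mu=\be).$$

\begin{theorem}\label{T:pl}
For $x,x'\in U$ and $\be\in P$ we have
$$q^{|\be|^2}(x1_\be,x'1_\be)=\int_\Sp\tr_V(1_\be x^*x')\,d\sigma(V).$$
On $\Sp_\nu$ the measure is
$$d\sigma=\chi^{-1}q^{|\nu|^2}\prod_{a=1}^ng_{i_a}
\prod_{a\ne a'}\zeta_{i_ai_{a'}}(z_a/z_{a'})\;dV .$$
\end{theorem}

{\it Proof.}
The elements $x,x'$ act on a regular $V$ with norm at most $C^{n+1}$. Hence the
first formula follows from Theorem \ref{T:tr} and (\ref{E:dom}).

The invariant vectors in $\F_{\mu\mu}$ are the multiples of $\Omega_\mu$, by
(\ref{E:hom}). So the trivial module has mass $\lim\chi_\mu^{-1}=\chi^{-1}$.

Now let $\nu'=\nu-\varpi_i$ be dominant. Take $\la=\mu+\nu$ and $\ka=\mu+\nu'$,
and let $\mu\to\infty$. Let $\Psi$ be the vertex operator with $w_\Psi=w_0$.
Then $\xi_0^0=v_\la$ and $\theta_0^0=1$, while the sum of all other
$(\theta_k^r)^{1/2}$ tends to zero. By (\ref{E:rec}), (\ref{E:term}) and
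(\ref{E:form}),
$$\sup_N\|\xi_N^0-L_N^{00}v_\la\|\to0,\qquad\langle\Psi,\Psi\rangle\to g_i^{-1}.$$
By (\ref{E:fatou}), the vector $A(\Psi\otimes w_0\otimes v_{\ka\mu})$ differs by
$o(1)$ from the field $\Lambda_a^{00}v_{\la\mu}(V)$. On $\Sp_\nu$ the vector
$v_{\la\mu}(V)$ has the top weight. So (\ref{E:top}) gives
$$\|\Lambda^{00}_av_{\la\mu}(V)\|^2=g_i^{-2}H^{-1}\|v_{\la\mu}(V)\|^2,\qquad
H=\prod_{a'\ne a}|\zeta_{ii_{a'}}(z_{a'}/z_a)|^2,$$
where $a'$ runs over roots of all colours.

By Theorem \ref{T:tr}(a), the measure $\|v_{\la\mu}(V)\|^2d\sigma$ on $\Sp_\nu$
converges in total variation to $q^{-|\nu|^2}d\sigma$. The same holds for $\ka$
and $\nu'$. Apply the isometry $A$ over any Borel set on which $H^{-1}$ is
bounded, and pass to the limit. We obtain
$$g_i^{-2}H^{-1}q^{-|\nu|^2}\,d\tilde\sigma(V,a)
=g_i^{-1}q^{-|\nu'|^2}\,dz\,d\sigma(V').$$
The measure $dV$, summed over $a$, equals $dz\,dV'$. The formula follows by
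induction on $n$.
\hfill$\Box$

\medskip
Next we define the many-particle states. The formal adjoint of
$\Psi\in\V^i_{\la\ka}$ is the $U$-map
$$\Psi^*:F_{\la\mu}\to(W_i\otimes F_{\ka\mu})((z^{-1})),\qquad
\Psi^*m=\sum_{k,s}z^kw_s\otimes\Psi(z^kw_s\otimes\cdot)^*m .$$
Choose an orthonormal basis of each $\V^i_{\la\ka}$. A {\it path} of type
$(i_1,\dots,i_n)$ from $\la$ to $\mu$ is a sequence
${\bf p}=(\Psi_1,\dots,\Psi_n)$ of basis elements
$\Psi_a\in\V^{i_a}_{\ka_{a-1}\ka_a}$, with $\ka_0=\la$ and $\ka_n=\mu$. The empty
path exists only for $\la=\mu$. Put
$$\Phi_{\bf p}=\chi_\mu^{-1/2}\,\Omega_\mu^*\,\Psi_n^*(z_n)\cdots\Psi_1^*(z_1):
F_{\la\mu}\longrightarrow W_{i_1}(z_1)\otimes\cdots\otimes W_{i_n}(z_n).$$
This product is to be read recursively. Given $\Phi_{\bf p'}$ for
${\bf p'}=(\Psi_2,\dots,\Psi_n)$, we form the Laurent series
$(1\otimes\Phi_{\bf p'})\Psi_1^*$ in $z_1^{-1}$ and continue it to $\T$ as in
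part (a) below.

For each dominant $\nu\in P$, fix an expression
$\nu=\varpi_{i_1}+\cdots+\varpi_{i_n}$. Let ${\cal P}^\nu_{\la\mu}$ be the finite
set of paths of this type.

\begin{theorem}\label{T:main}
Let $\la,\mu$ be dominant integral weights of the same positive level.

(a) For almost all $(z_2,\dots,z_n)\in\T^{n-1}$, the series
$(1\otimes\Phi_{\bf p'})\Psi_1^*$ converges for large $|z_1|$. It continues
meromorphically to $|z_1|>1$ and has a limit at almost every point of $\T$.

(b) The map $m\mapsto(\Phi_{\bf p}m)_{\bf p}$ extends to a unitary equivalence
$$\F_{\la\mu}\cong\bigoplus_\nu\int^\oplus_{\Sp_\nu}
W_{i_1}(z_1)\otimes\cdots\otimes W_{i_n}(z_n)\otimes
\ell^2({\cal P}^\nu_{\la\mu})\;dV ,$$
for any measurable ordering of the roots of equal colour. In particular, for
$m\in V(\la)\otimes V(-\mu)$,
$$\|m\|^2=\sum_{n\ge0}\frac1{n!}\sum_{i_1,\dots,i_n\in I_0}\ \sum_{\bf p}
\int_{\T^n}\|\Phi_{\bf p}(z_1,\dots,z_n)m\|^2\,dz_1\cdots dz_n .$$
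\end{theorem}

{\it Proof.}
We begin with an upper bound for the multiplicities. For finite dimensional
$V'$ and all but finitely many $z$, we claim that
\begin{equation}\label{E:up}
h_{\la\mu}(W_i(z)\otimes V')\le\sum_\ka\dim\V^i_{\la\ka}\;h_{\ka\mu}(V').
\end{equation}
By (\ref{E:hom}) it suffices to prove this over the field $\C((z^{-1}))$.

Let $\phi:F_{\la\mu}\to(W_i\otimes V')((z^{-1}))$ be a $U$-map. Contract it with
the dual module $W_i^\vee[z^{\pm1}]$ and take the constant term in $z$. This
gives a $U$-map
$$E\otimes V(-\mu)\longrightarrow V',\qquad E=W_i^\vee[z^{\pm1}]\otimes V(\la).$$
A vector $v\otimes\bar v'$ lies in the span of the vectors obtained by applying
the $e_j$ to vectors $v''\otimes\bar v_\mu$ with $\deg v''\le\deg v$. Hence
$\phi(v\otimes\bar v')$ has degree at most $\deg v+l$ in $z$, for a fixed $l$.
So the contracted map factors through $\bar E\otimes V(-\mu)$, where $\bar E$ is
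the quotient of $E$ by the submodule generated in degrees below $-l$.

The graded module $\bar E$ is integrable and its degrees are bounded below. It
is therefore a direct sum of shifted copies of the $V(\ka)$. Under the same
duality, each projection to a summand corresponds to some $z^k\Psi^*$, with $k$
bounded above. Thus $\phi$ is a combination over $\C((z^{-1}))$ of maps
$(1\otimes\phi')\Psi^*$ with $\phi'\in\Hom_U(F_{\ka\mu},V')$. This proves
(\ref{E:up}).

By Theorem \ref{T:pl}, $\sigma$ is equivalent to $dV$. We rescale the fibre maps
so that the measure is $dV$. Then the source (\ref{E:source}) and the target of
$A$ both carry the measure $dz\,dV'$. By Schur's lemma, $A$ is a field of
isometries
\begin{equation}\label{E:fib}
\bigoplus_\ka\V^i_{\la\ka}\otimes K_{\ka\mu}(V')\longrightarrow
K_{\la\mu}(W_i(z)\otimes V').
\end{equation}

We prove (a) by induction on $n$, together with the following statement. For
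almost every $V$ and any order of its roots, the $\Phi_{\bf p}$ form a basis of
$\Hom_U(F_{\la\mu},V)$, and they are the components of $m\mapsto m(V)$ in an
orthonormal basis of $K_{\la\mu}(V)$. This statement implies (b). For $n=0$ it
holds because $\chi_\mu^{-1/2}\Omega_\mu$ is a unit vector.

For the induction step, (\ref{E:fib}) and (\ref{E:up}) give, for almost all
$V=W_i(z_1)\otimes V'$,
$$\sum_\ka\dim\V^i_{\la\ka}\,h_{\ka\mu}(V')\le\dim K_{\la\mu}(V)\le
h_{\la\mu}(V)\le\sum_\ka\dim\V^i_{\la\ka}\,h_{\ka\mu}(V').$$
Hence (\ref{E:fib}) is unitary. It provides an orthonormal basis of
$K_{\la\mu}(V)$ indexed by the paths ${\bf p}=(\Psi_1,{\bf p'})$. The
corresponding components $\phi_{\bf p}$ of the fibre map form a basis of
$\Hom_U(F_{\la\mu},V)$.

It remains to identify $\phi_{\bf p}$ with $\Phi_{\bf p}$. For a basis element
$\Psi$ of any $\V^i_{\la\ka}$, write $Q^s_\Psi(z_1)$ for the operator in
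(\ref{E:Q}) attached to the root $z_1$. By the definition of $A$, the vector
$v=\phi_{\bf p}(v_{\la\mu})\in V_{\la-\mu}$ solves, at $z=z_1$, the finite linear
system
\begin{equation}\label{E:sys}
e_j^{\mu_j+1}v=0,\qquad
Q^s_\Psi(z)\,v=\delta_{\Psi\Psi_1}\,w_s\otimes\Phi_{\bf p'}(v_{\ka_1\mu})
\qquad(\mbox{all }j,s,\Psi).
\end{equation}
The solution is unique, because the $\phi_{\bf p}$ span (\ref{E:hom}) and the
$\Phi_{\bf p'}$ are linearly independent.

Now keep $V'$ fixed and let $z$ vary in the set $\cal D$ obtained from
$1\le|z|\le\infty$ by removing the roots $z_a$ of $V'$ of colour $i$. By
(\ref{E:R}), on $W_i(z)\otimes V'$ the function
$$(1-u)\prod_a(1-uz_a/z)\,L^{rs}(u/z)$$
is holomorphic for $|u|\le u_0$ and $|1/z|\le1$. Hence $z^{-N}L_N^{rs}$ is
bounded in $N$, locally uniformly on $\cal D$. By (\ref{E:rec}) the same is true
of $z^{-N}y_N^s$, which is a polynomial in $z^{-1}$. The series in (\ref{E:Q})
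therefore defines $Q_\Psi^s(z)$ as a continuous function on $\cal D$. For
$1<|z|\le\infty$ this function is holomorphic, and it is the locally uniform
limit of $z^{-N}y_N^s$.

Consider the formal series
$v(z)=(1\otimes\Phi_{\bf p'})\Psi_1^*v_{\la\mu}$. By $U$-linearity,
$$z^{-N}y_N^s\,v(z)=z^{-N}(1\otimes\Phi_{\bf p'})\Psi_1^*\,\Psi(z^Nw_s\otimes v_{\ka\mu}).$$
The coefficient of $z^{-k}$ in $z^{-N}\Psi_1^*\Psi(z^Nw_s\otimes v_{\ka\mu})$ lies
in a finite dimensional space independent of $N$. By Theorem \ref{T:vo}(a) it
tends to $\delta_{k0}\delta_{\Psi\Psi_1}w_s\otimes v_{\ka\mu}$. So $v(z)$ solves
(\ref{E:sys}) over $\C((z^{-1}))$.

By uniqueness, some maximal minor of the system is nonzero at $z_1$. By
continuity it does not vanish identically on $|z|>1$. Cramer's rule now shows
that $v(z)$ is the expansion of a meromorphic function on $1<|z|\le\infty$,
whose limit at $z_1$ is $\phi_{\bf p}(v_{\la\mu})$. The vector $v_{\la\mu}$
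generates $F_{\la\mu}$, and $U$ acts by Laurent polynomials in $z$. Hence (a)
holds and $\phi_{\bf p}=\Phi_{\bf p}$, which completes the induction.

Finally, the formula for $\|m\|^2$ follows by averaging over the
$n!/\prod n_i!$ orders of the colours.
\hfill$\Box$

\medskip
It follows that every bounded operator between spaces of states which commutes
with $\A$ is a field of finite matrices indexed by paths. The spectrum of such
an operator, for instance a transfer matrix, is thus determined by its action on
the many-particle states. We make no claim here about limits of finite lattices,
about twisted types, or about nonintegrable weights such as those of level
$-1/2$ in \cite{JKM}.

Taking $x=x'=1$ in Theorem \ref{T:pl} gives
$$\sum_{\be\in P}q^{|\be|^2}e^\be
=\sum_\nu\sigma(\Sp_\nu)\prod_{i\in I_0}(\operatorname{ch}W_i)^{n_i}.$$
So the integrals of $\prod_{a\ne a'}\zeta_{i_ai_{a'}}(z_a/z_{a'})$ are, up to
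explicit factors, the Taylor coefficients of the theta function in the
characters of the fundamental modules. For $\g=sl_2$ we have
$\zeta(u)=(u;q^4)_\infty(q^4u;q^4)_\infty/(q^2u;q^4)_\infty^2$, where
$(u;p)_\infty=\prod_{k\ge0}(1-up^k)$. The cases $n=0$ and $n=1$ then become the
identities of Gauss and Jacobi:
$$\sum_{k\in\bf Z}(-1)^kq^{2k^2}=(q^2;q^4)_\infty^2(q^4;q^4)_\infty,\qquad
\sum_{k\ge0}(-1)^k(2k+1)q^{2k(k+1)}=(q^4;q^4)_\infty^3 .$$

\end{document}
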